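\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\Perv}{\operatorname{Perv}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\MS}{\operatorname{MS}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
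\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bs}{\mathbf s}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varpi}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\title{Kazhdan--Laumon Gluing in Positive Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In this paper we carry out the construction of D.~Kazhdan and G.~Laumon
\cite{KL} for a split reductive group $G$ over the rings
$\OO_r=\OO/\vp^r$, $r\ge2$, where $\OO$ is the ring of integers of a
non-archimedean local field $\KK$. The conjecture on which the construction
rests is false for $r=1$. We prove that it is true for every $r\ge2$, and
we describe the resulting representations.

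Kazhdan proposed to obtain the representations attached to a non-split torus
as ``forms'' of the principal series (for local fields see \cite{K},
\cite{GeK}). The model is the Weil representation of $\SL_2$ in functions on
a quadratic extension, which is a form of its representation in functions on
the plane. The difficulty is that the Weyl group $W$ acts on functions on the
basic affine space $X=G/U$ by Fourier transforms, so there is no variety to
twist. Over a finite field Kazhdan and Laumon twist a category instead. They
glue $|W|$ copies of $\Perv(X)$ along the Fourier transforms. For $w\in W$
they take the Grothendieck group of objects fixed by the $w$-twisted
Frobenius, and divide it by the kernel of a pairing defined by traces on
Ext-groups. To make sense of this pairing they conjectured that the glued
category has finite cohomological dimension.

The foundations of the gluing were completed by A.~Polishchuk \cite{P}, and
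in the appendix to \cite{P} R.~Bezrukavnikov and Polishchuk disproved the
conjecture for $\SL_3$. The construction was rescued for non-singular
characters by A.~Braverman and Polishchuk \cite{BP}. Later
C.~Morton-Ferguson \cite{M} proved a weaker conjecture of Polishchuk and used
it to define the representations for all characters. These works concern
the finite field. We know of no version of the construction in positive
depth, which is the step needed to approach local fields.

We apply the same gluing to perverse sheaves on the jet scheme $X_r$ and
obtain an abelian category $\cA_r$. It is governed by a smooth separated
scheme $Y$, glued from $|W|$ copies of $T^*X$, on which $W$ acts by
automorphisms. Put $d=\dim X$, and let $\Fq$ be the residue field. Our
results are as follows. They hold in equal and in mixed characteristic, and
only (2) restricts the residue characteristic $p$.
\begin{enumerate}
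\item The category $\cA_r$ has finite cohomological dimension
(Theorem \ref{findim}).
\item If $r$ is even and $p$ is odd, then $\cA_r$ is a category of twisted
perverse sheaves on a jet scheme of $Y$. Over the ring of dual numbers it is
the category of perverse sheaves on the special fiber of $Y$
(Theorem \ref{geom}). Thus the analogy between the glued category and
sheaves on a scheme, which guides \cite{KL} and \cite{P}, becomes an
equivalence.
\item For every $w$ the Kazhdan--Laumon representation $V_w$ is a direct sum
of subspaces indexed by points of the $w$-twisted form of $Y$. Its dimension
is $q^{d(r-2)}$ times the number of $\Fq$-points of this form
(Theorem \ref{main}). In the situation of (2) it is an explicit space of
functions.
\item For every character $\theta$ of the twisted torus, however singular,
the component $V_{w,\theta}$ has a unique Whittaker vector up to a scalar
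(Theorem \ref{whit}). For $\GL_n$ and the Coxeter torus all these components
are irreducible (Theorem \ref{gln}). For any $G$ and generic $\theta$ the
component is irreducible. If moreover $G$ is semisimple and $w$ is elliptic,
it induces to an irreducible supercuspidal representation of $G(\KK)$
(Theorem \ref{generic}).
\end{enumerate}
The supercuspidal representations so obtained are not new: they belong to the
family constructed by P.~G\'erardin \cite{Ge}. We treat only unramified tori,
and we do not construct an action of $G(\KK)$ on a glued category.

The proofs rest on one observation. For $r\ge2$ a sheaf on $X_r$ can be
restricted to an open subset of $T^*X$, and the Fourier transforms move these
open subsets by birational involutions. Hence the gluing is that of a Zariski
covering. Its ingredients have earlier sources. Fourier transform along the
deeper half of the jets is the geometric form of the method of \cite{Ge}, and
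was applied to character sheaves by G.~Lusztig \cite{L2} (see also
\cite{BC}). The involutions give the quasi-classical Gelfand--Graev action,
studied over $\mathbb C$ in \cite{GiK} and \cite{Ga}. The normalization by
a Whittaker vector follows \cite{GuK}. Our use of affine open sets is a
microlocal version of the argument of L.~Positselski in \cite[8.1]{P}.

The paper is organized as follows. Section 1 sets up the microlocalization,
and section 2 constructs $Y$. In section 3 we prove the braid relations and
define $\cA_r$. Sections 4--7 contain the proofs of (1)--(4), in this order.

\bigskip

\noindent{\bf Notation.}
Let $k$ be an algebraic closure of $\Fq$, and $\breve\OO$ the completed
maximal unramified extension of $\OO$. We fix $r\ge2$ and put
$m=\lfloor r/2\rfloor$, $m'=r-m$. Schemes over $\OO$ are separated and of
finite type. For such a scheme $Z$ we denote by $Z_j$ the perfection of its
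Greenberg realization modulo $\vp^j$, regarded over $k$. Thus
$Z_j(k)=Z(\breve\OO/\vp^j)$. Perfection does not change \'etale sheaves, and
it makes the geometric Frobenius $\Fr$ an automorphism. We write $\D(Z_j)$
for $\D^b_c(Z_j,\Ql)$, $l\ne p$, with the perverse $t$-structure \cite{BBD}.
Tate twists are omitted. The symbol $\int_x$ denotes the $!$-direct image
along a variable $x$. A morphism between functors given by kernels always
means one induced by a morphism of kernels.

Let $R$ be the ring scheme $(\A^1)_r$. We fix a character $\psi$ of $\OO_r$
that is non-trivial on $\vp^{r-1}\OO_r$. For an $R$-valued function $f$ we
denote by $\LL(f)$ the pullback of the multiplicative local system on $R$
with trace function $\psi$. We constantly use \emph{orthogonality}: if $f$ is
a non-constant affine-linear function on a torsor under $(\vp^jR)^n$, then
$\LL(f)$ has no compactly supported cohomology. This gives Fourier inversion
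on the groups $(\vp^jR)^n$. The Fourier transform and its inverse are left
$t$-exact by Artin's vanishing theorem, so both are $t$-exact.

\section{Microlocalization on jet schemes}

\subsection{The microsupport}\label{ms}
Let $Z$ be smooth over $\OO$ of relative dimension $n$, and put
$P_Z=(T^*Z)_m$. An open subset of $T^*Z$ or of $(T^*Z)_1$ determines an open
subset of $P_Z$, which we denote by the same letter. Since $2m'\ge r$, two
points $x,x'$ of $Z_r$ that are congruent modulo $\vp^{m'}$ differ by a
tangent vector $x'-x\in\vp^{m'}T_xZ$. So $\xi(x'-x)\in R$ is defined for
every covector $\xi\in P_Z$ based at the reduction of $x$. For
$\NN\in\D(P_Z)$ and $K\in\D(Z_r)$ we set
$$(\NN\cdot K)(x')=\int_{\xi,x}\NN(\xi)\otimes\LL(\xi(x'-x))\otimes K(x)\,[2mn],$$
where the integral is over all such $\xi$ and $x$.

\begin{defi}
The \emph{microsupport} $\MS(K)$ is the set of $y\in P_Z(k)$ such that
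$\delta_y\cdot K\ne0$, where $\delta_y$ is the skyscraper sheaf. (We do not
take the closure.) For an open embedding $j:\Om\to P_Z$ we put
$e_\Om K=(j_!\Ql)\cdot K$. A morphism is an \emph{isomorphism over $\Om$} if
the microsupport of its cone does not meet $\Om$.
\end{defi}

\begin{lem}\label{basic}
(a) One has $\Ql\cdot K\simeq K$ and
$\MS(\NN\cdot K)=\{y\in\MS(K)\mid\NN_y\ne0\}$. If $\MS(K)$ is empty, then
$K=0$.

(b) If $\Om\to P_Z$ is an affine open embedding, then $e_\Om$ is $t$-exact.

(c) If $\MS(K)$ lies in a closed set, then so does the microsupport of every
subquotient of every ${}^pH^iK$.

(d) If $\Om$ is open, $\MS(K)\subset\Om$ and $\MS(K')\cap\Om=\emptyset$, then
$\Hom(K,K')=0$.

(e) The functor $\NN\mapsto\NN\cdot K$ has a right adjoint.
\end{lem}

\begin{proof}
The first assertion follows from orthogonality, and (e) from the six
operations. Suppose that $Z$ is \'etale over $\A^n$. Then the torsor
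$Z_r\to Z_{m'}$ is trivial, and the Fourier transform along its fibers is a
$t$-exact equivalence
\begin{equation}\label{hat}
\D(Z_r)\to\D(Z_{m'}\times_{Z_m}P_Z):K\mapsto\widehat K.
\end{equation}
By definition it takes $\NN\cdot K$ to $\pi^*\NN\otimes\widehat K$, where
$\pi$ is the projection to $P_Z$. Hence $\MS(K)$ is the image under $\pi$ of
the set where $\widehat K$ has non-zero stalks, and (a)--(d) are standard.
In general the operation $\NN\cdot K$ commutes with restriction to open
subsets of $Z$. So (a)--(c) are local, and (d) follows by the
Mayer--Vietoris sequence.
\end{proof}

In particular, the natural morphism $e_\Om K\to K$ is an isomorphism over
$\Om$. Every morphism $K'\to K$ with $\MS(K')\subset\Om$ factors through it
uniquely.

\subsection{Symplectic Fourier transform}
Let $V\to Z$ be a symplectic vector bundle of rank $2$, where $Z_1$ is
connected. The Fourier transform
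$$\FF(K)(y)=\int_xK(x)\otimes\LL(\lan x,y\ran)[2r]$$
is a $t$-exact involution of $\D(V_r)$. Its classical counterpart is the
Legendre transform $\si:T^*V\to T^*V$. It sends $(x,\xi)$ to $(y,\eta)$,
where $x$ and $y$ lie in one fiber and
\begin{equation}\label{legendre}
p_2^*\eta=p_1^*\xi+d\lan\ ,\ \ran\quad\text{at the point }(x,y)\in V\times_ZV.
\end{equation}
Here $y$ is determined by the condition $\xi(v)=\lan y,v\ran$ for vertical
vectors $v$, and then \eqref{legendre} determines $\eta$. Since the form is
alternating, $\si$ is an involution.

\begin{prop}\label{egorov}
There is an isomorphism $\FF(\NN\cdot K)\simeq\si_*\NN\cdot\FF(K)$, natural
in $\NN$ and $K$, which is the identity for $\NN=\Ql$.
\end{prop}

\begin{proof}
We compare the kernels, which are complexes in the variables
$(\xi,x,y)\in P_V\times V_r\times V_r$. Put $\eta=\si(\xi)$. Up to the same
shift, the two kernels are
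$$\int_{x'}\LL\big(\xi(x'-x)+\lan x',y\ran\big)\quad\text{and}\quad
\int_{y'}\LL\big(\lan x,y'\ran+\eta(y-y')\big).$$
In the first one $\xi$ is based at the reduction of $x$, and $x'$ runs over
the points of the fiber of $y$ that are congruent to $x$ modulo $\vp^{m'}$.
In the second one $\eta$ is based at the reduction of $y$, and $y'$ runs over
the points of the fiber of $x$ that are congruent to $y$.

Let $C$ be the closed subscheme where $\xi$ and $\eta$ are based at the
reductions of $x$ and $y$, and the images of $x$ and $y$ in $Z_{m'}$ agree.
Translating $x'$ by $v$ adds $\xi(v)+\lan v,y\ran$ to the first function. By
orthogonality the first kernel is supported on $C$. There it is a shift of
$\LL(f)$, where
\begin{equation}\label{phase}
f=\xi(x'-x)+\lan x',y\ran
\end{equation}
does not depend on $x'$. The same argument applies to the second kernel.
Evaluating \eqref{legendre} on the difference of the points $(x',y)$ and
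$(x,y')$, we see that the two functions on $C$ are equal.

For $\NN=\Ql$ we obtain an automorphism of the kernel of $\FF$. It is a
scalar, and we divide by it.
\end{proof}

Let $j:V^\circ\to V$ be the complement to the zero section. Put
$F=j^*\FF j_!$, an endofunctor of $\D(V^\circ_r)$, and
$\Om=T^*V^\circ\cap\si(T^*V^\circ)$.

\begin{cor}\label{cutoff}
The functor $F$ is right $t$-exact, and
$$F(\NN\cdot K)\simeq\si_!(\NN|_\Om)\cdot F(K),\qquad
\MS(FK)=\si(\MS(K)\cap\Om).$$
The morphism $F^2\to\Id$ induced by $j_!j^*\to\Id$ is an isomorphism over
$\Om$.
\end{cor}

\begin{proof}
The first assertions follow from the proposition and the right $t$-exactness
of $j_!$. The cone of $F^2K\to K$ has the form $j^*\FF(C)$, where $j^*C=0$.
Then $\MS(C)$ does not meet $T^*V^\circ$, so $\MS(j^*\FF C)$ does not meet
$\Om$.
\end{proof}

\section{Gluing of cotangent bundles}

\subsection{Setup}
Let $G$ be a split reductive group over $\OO$ whose derived group is
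non-trivial and simply connected. Let $T$ be a split maximal torus, and $U$
and $U^-$ the unipotent radicals of two opposite Borel subgroups containing
it. Lie algebras are denoted by Gothic letters. Let $(W,S)$ be the Weyl
group, $N$ the number of positive roots, and $h_\alpha\in\ft$ the
differential of the coroot $\alpha^\vee$. The scheme $X=G/U$ has relative
dimension $d=N+\dim T$. It has a base point $o$, a left action of $G$ and a
right action of $T$.

For $s\in S$, with simple root $\alpha_s$, fix the usual homomorphism
$\rho_s:\SL_2\to G$. Put
$$n_s=\rho_s\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
u_s(c)=\rho_s\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad
f_s=u_s'(0)\in\fu^-,$$
and define $n_w$ by reduced decompositions. Let $\chi:U^-\to\mathbb G_a$ be
the homomorphism that is trivial on the non-simple root subgroups and
satisfies $\chi(u_s(c))=-c$.

Put $Q_s=\rho_s(\SL_2)U$. Then $X$ is the complement to the zero section in
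the vector bundle $V_s=G\times^{Q_s}\A^2$ over $G/Q_s$, with $o=(1,0)$. We
give $V_s$ the $G$-invariant form with $\lan(a,b),(a',b')\ran=a'b-ab'$. Thus
$\lan o,n_s\alpha_s^\vee(z)o\ran=z$. This formula and $G$-invariance imply
\begin{equation}\label{tinv}
\lan xt,\,x's(t)\ran=\lan x,x'\ran\qquad(t\in T).
\end{equation}

\subsection{The involutions}
We write a point of $T^*X$ as a pair $(x,\xi)$, where $\xi\in\fg^*$ vanishes
on the Lie algebra of the stabilizer of $x$. The moment map for $T$ is
$\mu(go,\xi)=(g^{-1}\xi)|_{\ft}$. The Legendre transform for $V_s$ gives an
open subset $\Om_s\subset T^*X$ and a $G$-equivariant involution $\si_s$ of
$\Om_s$. It preserves $\xi$, because the form is $G$-invariant. By
\eqref{tinv} it satisfies $\si_s(yt)=\si_s(y)s(t)$. Explicitly,
\begin{equation}\label{explicit}
\si_s(o,\xi)=(x',\xi),\qquad x'=\big(-\xi(f_s),\ \xi(h_{\alpha_s})\big).
\end{equation}

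Embed $\ft^*$ in $\fg^*$ as the forms vanishing on the root spaces. Let
$\ft^\circ\subset\ft^*$ be the open subset where all $\eta(h_\alpha)$ are
invertible. For $\eta\in\ft^\circ$ the map $u\mapsto u\eta$ is an isomorphism
from $U$ to $\eta+(\ft+\fu)^\perp$. Indeed, it is triangular with respect to
the height of roots, with diagonal entries $\pm\eta(h_\alpha)$. Hence
$(g,\eta)\mapsto(go,g\eta)$ identifies $G\times\ft^\circ$ with
$\mu^{-1}(\ft^\circ)$. By \eqref{explicit}, in these coordinates
$\si_s(g,\eta)=(gn_s\alpha_s^\vee(-\eta(h_{\alpha_s})),s\eta)$.

For a word $\bs=(s_1,\dots,s_n)$ with product $w$, let $\Om_\bs$ be the open
set on which all the steps of $\si_\bs=\si_{s_1}\circ\dots\circ\si_{s_n}$ are
defined. If $\bs$ is reduced, then the roots
$\beta_i=s_1\cdots s_{i-1}\alpha_{s_i}$ are the positive roots $\beta$ with
$w^{-1}\beta<0$, and
\begin{equation}\label{regular}
\si_\bs(g,\eta)=\Big(gn_{w^{-1}}\prod_i\beta_i^\vee\big((w\eta)(h_{\beta_i})\big),\ w\eta\Big).
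\end{equation}
This depends only on $w$. So the $\si_s$ generate an action of $W$ on
$G\times\ft^\circ$, and $\mu\circ\si_s=s\mu$.

\begin{lem}\label{closed}
If $\bs$ is reduced, then the graph of $\si_\bs:\Om_\bs\to T^*X$ is closed in
$T^*X\times T^*X$.
\end{lem}

\begin{proof}
We use the valuative criterion. Let $A$ be a discrete valuation ring over
$\OO$, with uniformizer $\pi$ and fraction field $A'$. Since $X/T$ is proper,
every $y\in T^*X(A')$ can be written uniquely as $y^\circ\cdot\lambda(\pi)$,
with $y^\circ\in T^*X(A)$ and a cocharacter $\lambda=\lambda(y)$. The
Legendre transform of $y^\circ$ is an $A$-point of $T^*V_s$. If
$y\in\Om_s(A')$, then its base point is $\pi^a$ times a primitive vector with
$a\ge0$, and $a=0$ exactly when $y^\circ\in\Om_s(A)$. Thus
$\lambda(\si_sy)=s\lambda(y)+a\alpha_s^\vee$.

Now suppose that $y\in\Om_\bs(A')$ and that both $y$ and $\si_\bs y$ are
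$A$-points. Then $0=\lambda(\si_\bs y)=\sum a_i\beta_i^\vee$ with $a_i\ge0$.
The $\beta_i$ are positive, so all $a_i$ vanish and $y\in\Om_\bs(A)$.
\end{proof}

\subsection{The scheme $Y$}
By Lemma \ref{closed}, the graph of $\si_\bs$ for reduced $\bs$ is the
closure of the graph of \eqref{regular}. So it depends only on $w$, and we
write $\Om_w$ and $\si_w$. For an arbitrary word $\bs$ with product $w$ the
graph of $\si_\bs$ lies in this closure. Hence $\Om_\bs\subset\Om_w$, and
$\si_\bs$ is the restriction of $\si_w$.

We can therefore glue copies $Y^v$, $v\in W$, of $T^*X$ into a scheme $Y$. We
call them \emph{charts}, and denote by $y_v\in T^*X$ the coordinate of a
point $y\in Y^v$. Such a point lies in $Y^{uv}$ if and only if
$y_v\in\Om_u$, and then $y_{uv}=\si_u(y_v)$. The scheme $Y$ is smooth, and it
is separated by Lemma \ref{closed}.

The group $W$ acts on $Y$ by $(wy)_v=y_{vw}$. The action of $G\times T$ on
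$Y^1$ extends to $Y$, with $t$ acting on $Y^v$ through $v(t)$. This gives an
action of $G\times(T\rtimes W)$. The moment maps on $Y^1$ extend to a
$W$-invariant map $\xi:Y\to\fg^*$ and a $W$-equivariant map $\mu:Y\to\ft^*$.
The open set $\mu^{-1}(\ft^\circ)=G\times\ft^\circ$ lies in all the charts.

\begin{lem}\label{slice}
The closed subscheme $Y^\chi\subset Y$ where $\xi|_{\fu^-}=d\chi$ lies in all
the charts, over the open cell $U^-To\subset X$. The map
$\mu:Y^\chi\to\ft^*$ is a $U^-\times T$-torsor.
\end{lem}

\begin{proof}
The stabilizer in $U^-$ of a point outside the open cell contains a
$U^-$-conjugate of one of the subgroups $u_s(\mathbb G_a)$. The form $d\chi$
does not vanish on its Lie algebra. So the intersection of $Y^\chi$ with a
chart lies in $T^*(U^-\times T)$, where it is $U^-\times T\times\ft^*$. By
\eqref{explicit} this intersection is contained in each $\Om_s$, and $\si_s$
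preserves it.
\end{proof}

\section{Gluing of perverse sheaves}

\subsection{Braid relations}
Let $F_s$ be the functor of Corollary \ref{cutoff} for the bundle $V_s$. It
acts on $\D(X_r)$, and on $\D((X\times X)_r)$ through the second variable.
For a word $\bs$ put $F_\bs=F_{s_1}\circ\dots\circ F_{s_n}$. Up to a fixed
shift its kernel is $K(\bs)=F_\bs(\delta)$, where $\delta$ is the constant
perverse sheaf on the diagonal. The microsupport of $\delta$ consists of the
pairs $(-y,y)$ of opposite covectors. Hence
\begin{equation}\label{mskernel}
\MS(K(\bs))=\{(-y,\si_\bs y)\mid y\in\Om_\bs\}.
\end{equation}

\begin{prop}\label{braid}
If $\bs$ is a reduced word for $w$, then $K(\bs)$ is a simple perverse sheaf
whose isomorphism class depends only on $w$.
\end{prop}

\begin{proof}
Put $s=s_1$ and $K=K(s_2,\dots,s_n)$. By induction $K$ is simple, so
$K'=j^*\FF j_{!*}K$ is simple or zero. The morphism $K(\bs)=F_sK\to K'$ is
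surjective on ${}^pH^0$. As in the proof of Corollary \ref{cutoff}, it is an
isomorphism over $T^*X\times\Om_s$. The set \eqref{mskernel} is contained in
$T^*X\times\Om_s$, and it is closed by Lemma \ref{closed}. So it contains
$\MS(K')$ by Lemma \ref{basic}(c). Therefore the cone has empty microsupport,
and $K(\bs)\simeq K'$. This sheaf is non-zero by \eqref{mskernel}.

Up to a shift, $K(\bs)$ is the direct image of $\LL(\sum z_i)$ from the
space of chains $(x_n,\dots,x_0)$ under the map to $(x_n,x_0)$. Here $x_i$
and $x_{i-1}$ lie in one fiber of $V_{s_i}$, and $z_i=\lan x_i,x_{i-1}\ran$.
Let $\mathcal U\subset X\times X$ be the open set of pairs whose relative
position is not strictly less than $w^{-1}$. A chain lies over $\mathcal U$
if and only if all $z_i$ are invertible. By the Bruhat decomposition (cf.\
\cite[5.3]{P}), to give such a chain is to give units $z_i$ and a pair
$(x_n,x_0)$ in the $G$-orbit of
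$\big(o,\ n_{w^{-1}}\prod\beta_i^\vee(z_i)o\big)$. If we index the $z_i$ by
the roots $\beta_i$, this description involves only $w$.

So the restriction of $K(\bs)$ to $\mathcal U_r$ depends only on $w$. It is
non-zero by \eqref{mskernel} and \eqref{regular}, and hence it determines the
simple sheaf $K(\bs)$.
\end{proof}

We choose a reduced word for each $w$, and write $F_w$ and $K(w)$.

\subsection{The gluing data}
Let $\WW\in\D(X_r)$ be the local system $\LL(\chi)$ on the orbit $U_r^-o$,
extended by zero. This orbit is a union of lines in the fibers of $V_s$,
namely the translates of $\{(1,c)\}$ by the unipotent radical of the opposite
parabolic subgroup. We have
$$-c+\lan(1,c),(a,b)\ran=(a-1)c-b.$$
So orthogonality gives $\FF j_!\WW\simeq j_!\WW$. Hence $F_s\WW\simeq\WW$,
and $F_s^2\WW\to\WW$ is an isomorphism.

\begin{lem}\label{rigid}
Let $\bs$ be any word with product $w$. Then $\Hom(K(\bs),K(w))$ is
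one-dimensional. A non-zero morphism $F_\bs\to F_w$ is an isomorphism on
$\WW$, and on every object it is an isomorphism over $\si_w(\Om_\bs)$.
\end{lem}

\begin{proof}
One can pass from $\bs$ to the chosen reduced word by braid moves and
deletions of subwords $(s,s)$. Proposition \ref{braid} and the morphisms
$F_s^2\to\Id$ then give a morphism $c:F_\bs\to F_w$ that is an isomorphism on
$\WW$. A braid move does not change $\Om_\bs$. For a deletion leading from
$\bs'$ to $\bs''$ we have $\Om_{\bs'}\subset\Om_{\bs''}$. By Corollary
\ref{cutoff} the microsupport of the corresponding cone lies in
$\si_w(\Om_{\bs''}-\Om_{\bs'})$. So $c$ is an isomorphism over
$\si_w(\Om_\bs)$.

In the same way $K(\bs)\to K(w)$ is an isomorphism over
$T^*X\times\si_w(\Om_\bs)$. This open set meets $\MS(K(w))$. By Lemma
\ref{basic}(c) the simple sheaf $K(w)$ does not occur in the cohomology of
the cone, so it occurs exactly once in ${}^pH^0K(\bs)$. Since
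$K(\bs)\in{}^p\D^{\le0}$, the space of morphisms has dimension at most one.
\end{proof}

Choose isomorphisms $\gamma_w:F_w\WW\to\WW$ with $\gamma_1=\operatorname{id}$.
By the lemma there is a unique morphism $\nu_{u,v}:F_uF_v\to F_{uv}$ such
that
\begin{equation}\label{normal}
\gamma_{uv}\circ\nu_{u,v}(\WW)=\gamma_u\circ F_u(\gamma_v).
\end{equation}

\begin{thm}
The functors $F_w$ and the morphisms $\nu_{u,v}$ form a $W$-gluing data in
the sense of \cite[1.4, 3.1]{P}.
\end{thm}

\begin{proof}
The $F_w$ are right t-exact, and $\nu_{1,u}=\nu_{u,1}=\operatorname{id}$. If
the lengths of $u$ and $v$ add up, then $\nu_{u,v}$ is an isomorphism by
Proposition \ref{braid}. By \eqref{normal} the two morphisms
$F_uF_vF_w\to F_{uvw}$ agree on $\WW$, so they are equal by Lemma
\ref{rigid}.
\end{proof}

\begin{defi}
An object of $\cA_r$ is a collection of sheaves $A_v\in\Perv(X_r)$, $v\in W$,
with morphisms $a_{u,v}:F_uA_v\to A_{uv}$ such that
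$a_{1,v}=\operatorname{id}$ and
$a_{u',uv}\circ F_{u'}(a_{u,v})=a_{u'u,v}\circ\nu_{u',u}$.
\end{defi}

By \cite[1.1, 1.2]{P} this category is abelian, and the exact functor
$A\mapsto A_v$ has the left adjoint $j_{v,!}M=({}^pH^0F_{uv^{-1}}M)_{u\in W}$.
Another choice of the $\gamma_w$ gives isomorphic gluing data. The group $W$
acts on $\cA_r$ by right translation of the indices.

We normalize the isomorphisms $\Fr^*K(w)\simeq K(w)$ so that the $\gamma_w$
respect the natural Weil structure of $\WW$. By Lemma \ref{rigid} they are
then compatible with $\nu$, so $\Fr^*$ acts on $\cA_r$. The kernels are
equivariant under $G_r\times T_r$ by \eqref{tinv}. Since this group is
connected, the morphisms $\nu_{u,v}$ are equivariant too. So $(g,t)$ acts on
$\cA_r$, taking $A_v$ to its direct image under $x\mapsto gx\,v(t)$.

\section{Cohomological dimension}

\subsection{Localization over $Y$}
The following lemma is the point where $r\ge2$ differs from $r=1$.

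\begin{lem}\label{key}
For every $A\in\cA_r$ the morphism $a_{u,v}:F_uA_v\to A_{uv}$ is an
isomorphism over $\Om_{u^{-1}}$.
\end{lem}

\begin{proof}
The structure morphisms of $A$ give three arrows
$$F_uF_{u^{-1}}F_uA_v\to F_uF_{u^{-1}}A_{uv}\to F_uA_v\to A_{uv}.$$
The composition of the last two is $\nu_{u,u^{-1}}$, which is an isomorphism
over $\Om_{u^{-1}}$ by Lemma \ref{rigid}. The composition of the first two is
$F_u(\nu_{u^{-1},u})$. It is an isomorphism, because $F_u$ kills every
complex whose microsupport misses $\Om_u$. So after we apply
$e_{\Om_{u^{-1}}}$ the middle arrow has a left and a right inverse, and all
three arrows become invertible.
\end{proof}

Thus the sets $\MS(A_v)$ glue to a subset of $Y_m(k)$, which we call the
\emph{support} of $A$.

Let $\Om\subset Y_1$ be an affine open subset, and $\Om^v$ its intersection
with the chart $Y^v$. Since $Y$ is separated, $\Om^v\to(T^*X)_1$ is an affine
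morphism. So the complexes $e_{\Om^v}A_v$ are perverse. The morphism
$F_ue_{\Om^v}A_v\to A_{uv}$ factors uniquely through
\begin{equation}\label{local}
F_ue_{\Om^v}A_v\to e_{\Om^{uv}}A_{uv}.
\end{equation}
This defines an object $A_\Om=(e_{\Om^v}A_v)_v$ with a morphism $A_\Om\to A$.

Let $\cA(\Om)\subset\cA_r$ be the full subcategory of objects with support in
$\Om$. The functor $A\mapsto A_\Om$ is exact, and $A_\Om\to A$ is invertible
exactly for $A\in\cA(\Om)$. So $\cA(\Om)$ is abelian, and its inclusion into
$\cA_r$ is exact with the exact right adjoint $A\mapsto A_\Om$.

Now assume that $\Om\subset Y^v$. Let $\D_\Om\subset\D(X_r)$ consist of the
complexes with microsupport in $\Om=\Om^v$, and let $\Perv_\Om$ consist of
the perverse ones.

\begin{lem}\label{ext}
The functor $A\mapsto A_v$ is an equivalence $\cA(\Om)\to\Perv_\Om$. For all
$A,B\in\cA_r$ it induces isomorphisms
$$\Ext^i_{\cA_r}(A_\Om,B)\simeq\Hom_{\D(X_r)}(e_\Om A_v,e_\Om B_v[i]).$$
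\end{lem}

\begin{proof}
We have $\Om^{uv}=\si_u(\Om^v\cap\Om_u)\subset\Om_{u^{-1}}$. By Lemma
\ref{key} the morphism \eqref{local} is an isomorphism over $\Om^{uv}$. Both
its sides have microsupport in $\Om^{uv}$, so it is an isomorphism. Thus every
$A\in\cA(\Om)$ is isomorphic to $j_{v,!}A_v$, and the functor is fully
faithful. An object $M\in\Perv_\Om$ is the image of $(j_{v,!}M)_\Om$.

An adjunction between exact functors extends to Ext-groups. Applying this to
the inclusions of $\cA(\Om)$ and of $\Perv_\Om$, we get
$$\Ext^i_{\cA_r}(A_\Om,B)=\Ext^i_{\cA(\Om)}(A_\Om,B_\Om)
=\Ext^i_{\Perv(X_r)}(e_\Om A_v,e_\Om B_v).$$
By Beilinson's theorem \cite{Be} the last group can be computed in $\D(X_r)$.
\end{proof}

\subsection{The \v Cech resolution}
Cover $(T^*X)_1$ by finitely many affine open subsets defined over $\Fq$, and
take a copy of this covering in every chart. We get a covering
$\Om(1),\dots,\Om(n)$ of $Y_1$ whose members are permuted by $W$. For a
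non-empty $I\subset[1,n]$ the intersection $\Om(I)=\bigcap_{i\in I}\Om(i)$ is
affine and lies in a chart.

\begin{thm}\label{findim}
For all $A,B\in\cA_r$ the spaces $\Ext^i_{\cA_r}(A,B)$ are
finite-dimensional, and they vanish for $i\ge2rd+n$.
\end{thm}

\begin{proof}
Consider the \v Cech complex
\begin{equation}\label{cech}
0\to A_{\Om([1,n])}\to\dots\to\bigoplus_{|I|=2}A_{\Om(I)}\to
\bigoplus_iA_{\Om(i)}\to A\to0.
\end{equation}
Each of the exact functors $A\mapsto A_{\Om(i)}$ makes it contractible, and
no non-zero object is killed by all of them. So it is exact. For perverse
sheaves $M$, $M'$ on a variety of dimension $rd$, the space $\Hom(M,M'[i])$
is dual to $H_c^{-i}(M\otimes\mathbb DM')$. It is finite-dimensional and
vanishes for $i>2rd$. It remains to apply Lemma \ref{ext}.
\end{proof}

\section{Geometric realization}

\subsection{Formulation of the theorem}
In this section $r=2m$ and $p$ is odd. Let $\lambda_0$ be the Liouville form
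on $T^*X$, and put $\phi=\mu(\frac12\sum_{\alpha>0}h_\alpha)$. If
$y\in\Om_s$ and $\si_sy$ have the base points $x$ and $x'$, then
$\lan x,x'\ran=-\mu(h_{\alpha_s})$ by \eqref{explicit}. Hence
\begin{equation}\label{liouville}
\si_s^*\phi=\phi+\lan x,x'\ran,\qquad
\si_s^*\lambda_0=\lambda_0+d\lan x,x'\ran,
\end{equation}
the second equality being \eqref{legendre}. So $\lambda_0-d\phi$ extends to a
$1$-form $\lambda$ on $Y$ that is invariant under $G\times(T\rtimes W)$.

The projection $Y_r\to Y_m$ is a torsor under $\vp^mTY$. Let
$\Perv_\lambda(Y_r)$ be the category of perverse sheaves $M$ on $Y_r$ that are
equivariant in the sense that $M(y+v)\simeq\LL(\lambda(v))\otimes M(y)$ in the
variables $(y,v)$. A local section of the torsor identifies such sheaves with
perverse sheaves on an open subset of $Y_m$.

\begin{thm}\label{geom}
There is an equivalence $\cA_r\simeq\Perv_\lambda(Y_r)$ that commutes with
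$G_r\times T_r$, with $W$ and with $\Fr^*$. If $\OO=\Fq[[\vp]]$ and $r=2$,
then $\cA_2\simeq\Perv(Y_1)$, compatibly with $W$ and $\Fr^*$.
\end{thm}

\subsection{Proof of Theorem \ref{geom}}
For $K\in\D(X_r)$ define complexes on $(T^*X)_r$ by
$$\beta_0K(x,\xi)=\int_{x'\equiv x\bmod\vp^m}\LL(\xi(x-x'))\otimes K(x')[rd],
\qquad\beta K=\LL(-\phi)\otimes\beta_0K.$$
Locally $\beta_0$ is the equivalence \eqref{hat}, followed by the shifted
pullback to $(T^*X)_r$ and the twist by the rank one local system that
imposes equivariance for $\lambda_0$. Hence $\beta$ is an equivalence
$\Perv(X_r)\to\Perv_\lambda((T^*X)_r)$. It has a left inverse given by a
kernel: remove the twist by $\LL(-\phi)$ and integrate over $\xi$.

The same formula defines $\beta_0$ for $V_s$. Let $y\in(T^*V_s)_r$ and
$\si(y)$ have the base points $a$ and $b$. We apply the computation in the
proof of Proposition \ref{egorov} at the point $b$, and take $x'=a$ in
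\eqref{phase}. This gives
$$\beta_0(\FF K)(\si y)\simeq\LL(\lan a,b\ran)\otimes\beta_0K(y).$$
By \eqref{liouville} we get $\beta F_s\simeq\si_{s,!}\beta$, and hence
$\beta F_w\simeq\si_{w,!}\beta$. Here $\si_{w,!}$ denotes restriction to
$\Om_w$ followed by the $!$-direct image under $\si_w$.

Let $y_0$ be the point of $Y^\chi$ over $o$ with $\mu(y_0)=0$. It is fixed by
$\Fr$, and by all $\si_s$ according to \eqref{explicit}. The stalk of
$\beta\WW$ at $y_0$ is one-dimensional. Choose the $\gamma_w$ so that they
induce the identity on this stalk. Then the tautological morphisms
$\si_{u,!}\si_{v,!}\to\si_{uv,!}$ satisfy \eqref{normal}, so they correspond
to the $\nu_{u,v}$. For the same reason the Frobenius structures correspond.

Thus $\beta$ identifies our gluing data with that of the open covering of $Y$
by the charts. The category glued from the latter is $\Perv_\lambda(Y_r)$,
by \cite[Theorem 1.2.1]{P}. If $\OO=\Fq[[\vp]]$ and $r=2$, then $Y$ is
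defined over $\Fq$ and $Y_2$ is the perfection of its tangent bundle. So we
can restrict to the zero section. \qed

\section{Twisted forms}

\subsection{Formulation of the theorem}
We return to arbitrary $r\ge2$ and $p$. Fix $w\in W$ and put
$\Fr_w=w\circ\Fr$. We denote by $Y(w,j)$, $T(w,j)$ and $\ft^*(w,j)$ the sets
of fixed points of $\Fr_w$ on $Y_j$, $T_j$ and $\ft^*_j$. These are the
$\OO_j$-points of the unramified forms defined by $w$.

Define an autoequivalence of $\cA_r$ by $(\Theta_wA)_v=\Fr^*A_{vw^{-1}}$. It
replaces the support by its preimage under $\Fr_w$. A \emph{Weil object} is
an object $A$ with an isomorphism $\Theta_wA\to A$. For two Weil objects we
get an automorphism $\varphi$ of $\Ext^i(A,B)$, and by Theorem \ref{findim}
we can put
$$(A,B)=\sum_i(-1)^i\Tr(\varphi^{-1},\Ext^i_{\cA_r}(A,B)).$$
Following \cite{KL}, we define $V_w$ as the quotient of the Grothendieck group
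of Weil objects, tensored with $\Ql$, by the left kernel of this pairing. It
is a representation of $G(\OO_r)\times T(w,r)$. Multiplying a Weil structure
by a scalar multiplies the class in $V_w$ by that scalar. For $y\in Y(w,m)$
let $V_{w,y}\subset V_w$ be the span of the Weil objects supported at $y$.

\begin{thm}\label{main}
One has $V_w=\bigoplus_{y\in Y(w,m)}V_{w,y}$. The space $V_{w,y}$ has a basis
of $q^{d(m'-m)}$ simple Weil objects, orthonormal for the pairing. In
particular,
$$\dim V_w=q^{d(r-2)}\,|Y(w,1)|.$$
\end{thm}

For example, if $G=\SL_2$, then $Y=\A^4-\{0\}$, and
$\dim V_w=q^{2r}-q^{2r-4}$ for both elements $w$.

\begin{cor}
If $r$ is even and $p$ is odd, then $V_w$ is the space of functions $f$ on
$Y(w,r)$ such that $f(y')=\psi(\lambda(y'-y))f(y)$ whenever $y'\equiv y$
modulo $\vp^m$.
\end{cor}

\begin{proof}
Under Theorem \ref{geom} the simple object supported at a point of $Y(w,m)$
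becomes the equivariant rank one local system on the fiber over that point.
Send it, with any Weil structure, to its trace function.
\end{proof}

\subsection{A trace formula}
Let $\D$ be a full triangulated subcategory of the constructible derived
category of a variety, and $\Theta$ an autoequivalence of $\D$. Weil objects
of $\D$ and their pairing are defined as above. Let $P$ be the perfection of
a variety over $k$ with a Frobenius endomorphism $\Fr_P$. Suppose that we have
a functor $\D(P)\times\D\to\D:(\NN,A)\mapsto\NN\cdot A$, exact in each
variable, such that
\begin{itemize}
\item $\Ql\cdot A\simeq A$, and $\NN\mapsto\NN\cdot A$ has a right adjoint;
\item there is a natural isomorphism
$\Theta(\NN\cdot A)\simeq\Fr_P^*\NN\cdot\Theta A$, which is the identity for
$\NN=\Ql$.
\end{itemize}

\begin{lem}\label{trace}
For Weil objects $A$, $B$ of $\D$ one has $(A,B)=\sum_y(\delta_y\cdot A,B)$,
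where $y$ runs over the fixed points of $\Fr_P$.
\end{lem}

\begin{proof}
Let $\mathcal H\in\D(P)$ represent the functor
$\NN\mapsto\Hom(\NN\cdot A,B)$. Applying $\Theta$ and the Weil structures, we
get natural bijections $\Hom(\NN,\mathcal H)\to\Hom(\Fr_P^*\NN,\mathcal H)$.
By the Yoneda lemma they come from a Weil structure on $\mathcal H$. Now take
for $\NN$ the shifts of $\Ql$ and of $\delta_y$. We see that $(A,B)$ and
$(\delta_y\cdot A,B)$ are the traces of the inverse Frobenius on
$R\Gamma(P,\mathcal H)$ and on the costalk of $\mathcal H$ at $y$. So the
assertion is Grothendieck's trace formula for the Weil complex
$\mathbb D\mathcal H$.
\end{proof}

Let $\Om\subset Y^v$ be one of the sets $\Om(I)$, and assume that it is stable
under $\Fr_w$. The equivalence of Lemma \ref{ext} takes $\Theta_w$ to the
restriction of the $t$-exact autoequivalence
\begin{equation}\label{theta}
\Theta=\Fr^*F_u,\qquad u=vw^{-1}v^{-1},
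\end{equation}
of $\D_\Om$. Hence $(A_\Om,B)=(e_\Om A_v,e_\Om B_v)$. By Lemma \ref{basic}(e)
and Corollary \ref{cutoff}, Lemma \ref{trace} applies to $\D_\Om$, with
$P\subset Y_m$ the preimage of $\Om$ and $\Fr_P=\Fr_w$.

\subsection{Objects supported at a point}\label{point}
For $y\in P_X(k)$ let $\D_y$ consist of the complexes with microsupport in
$\{y\}$. Let $\fB\subset X_r$ be the fiber over the base point of $y$, and
$b:\fB\to\fB'$ the projection to its image in $X_{m'}$. Then $\fB'$ is an
affine space of dimension $e=d(m'-m)$. Choose a function $f$ over $\breve\OO$,
defined near the base point, whose differential there is $y$. By \eqref{hat}
the functor
$$I_f:\D(\fB')\to\D_y:M\mapsto\LL(f)\otimes b^*M[md]$$
is a $t$-exact equivalence. The formula shows that the inclusion
$\D_y\subset\D(X_r)$ has a right adjoint.

\begin{lem}\label{fiber}
Let $\Theta$ be as in \eqref{theta}, and let $y\in\Om$ be fixed by $\Fr_w$.
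Then there is a $t$-exact equivalence $I:\D(\A^e)\to\D_y$ under which
$\Theta$ becomes $M\mapsto\mathcal T\otimes\Fr^*M$, where $\mathcal T$ is a
sheaf with one-dimensional stalks.
\end{lem}

\begin{proof}
For even $r$ we have $e=0$, and this is clear. Let $r$ be odd, so that $e=d$.
We use the standard generators of the geometric Weil representation (cf.\
\cite{LL}). Put $\LL_0(a)=\LL(\vp^{r-1}a)$, an Artin--Schreier sheaf on
$\mathbb G_a$. We call an autoequivalence of $\D(\A^d)$ \emph{metaplectic} if
it is a composition of functors of three kinds: pullbacks by affine-linear
automorphisms, tensor products with $\LL_0(Q)$ for polynomials $Q$ of degree
at most $2$, and the symplectic Fourier transform in the last two variables.

\emph{Step 1.} We claim that $I_f^{-1}\Theta I_f\simeq\Fr^*\Psi$ with $\Psi$
metaplectic. By Taylor's formula two choices of $f$ differ on $\fB$ by a
constant plus $\vp^{r-1}Q\circ b$ with $\deg Q\le2$. Two systems of \'etale
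coordinates give identifications $\fB'\simeq\A^d$ that differ by an
affine-linear map. So we may choose $f$ and the coordinates separately for
each factor of $\Theta$.

For $\Fr^*$ we take Frobenius-conjugate choices on the two sides. For $F_s$
we trivialize $V_s$ locally, as a symplectic bundle. Let $a,a'\in\breve\OO^2$
lift the fiber coordinates of the base points of the given covector and of
its image under $\si_s$. We can use the functions $f_0-\lan x,a'\ran$ and
$f_0+\lan a,x'\ran$, where $f_0$ is a function on the base. The identity
$$-\lan x,a'\ran+\lan x,x'\ran-\lan a,x'\ran=\lan x-a,x'-a'\ran-\lan a,a'\ran$$
shows that $F_s$ becomes the Fourier transform in two variables. This proves
the claim.

\emph{Step 2.} For $z=(a,c)\in\A^d\times\A^d$ put
$\tau_zM(x)=\LL_0(c\cdot x)\otimes M(x-a)$. For a metaplectic $\Psi$ there
are a symplectic linear map $g$, its \emph{symbol}, and a rank one local
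system $\MM$ on $\A^{2d}$ such that
\begin{equation}\label{symbol}
\Psi\tau_z\simeq\MM(z)\otimes\tau_{gz}\Psi
\end{equation}
as kernels depending on $z$. It is enough to check this for the generators.
Their symbols are the elements of $\GL_d$, the maps
$(a,c)\mapsto(a,c+Ha)$ with $H$ the Hessian of $Q$, and a map that exchanges
the last two coordinates of $a$ with those of $c$, up to order and sign.

Let $\Sigma$ be $\operatorname{Sp}_{2d}$ if $p$ is odd. If $p=2$, let $\Sigma$
be the identity component of the orthogonal group of the form $a\cdot c$. The
symbols of the first two kinds generate a maximal parabolic subgroup of
$\Sigma$, and the last symbol lies in $\Sigma$ but not in this subgroup. So
the symbols make up all of $\Sigma(k)$.

\emph{Step 3.} If $\Psi_1$ is metaplectic with symbol $g_1$, then
$\Psi_1^{-1}\Fr^*\Psi\Psi_1\simeq\Fr^*\Psi'$, where $\Psi'$ is metaplectic
with symbol $\Fr(g_1)^{-1}gg_1$. By Lang's theorem for $\Sigma$ we can
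therefore assume that $g=1$. Put $a=0$ in \eqref{symbol}. At every point
$(x,x')$ where the kernel of $\Psi$ is non-zero, the local system
$\LL_0(c\cdot(x-x'))$ in the variable $c$ is isomorphic to $\MM(0,c)$. So
$x-x'$ is constant on the support of the kernel.

Thus $\Psi$ is a translation followed by the tensor product with a complex.
The translation is removed by one more conjugation, using Lang's theorem for
$\A^d$. Since $\Psi$ is a $t$-exact equivalence, its values on skyscraper
sheaves show that the stalks of the complex are one-dimensional and lie in
degree $0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
In the notation of Lemma \ref{fiber}, the $q^e$ objects
$E_{y,a}=I(\delta_a)$, $a\in\Fq^e$, admit Weil structures. We choose them,
and regard the $E_{y,a}$ as Weil objects of $\cA_r$ supported at $y$. By
Lemma \ref{ext} and the full faithfulness of $I$, they are orthonormal.

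Let $A$, $B$ be Weil objects of $\D_\Om$. Write $\delta_y\cdot A=I(M)$, and
let $B'$ be the image of $B$ under the right adjoint of $I$. Then $M$ and
$B'$ are Weil objects for $\mathcal T\otimes\Fr^*$, and
$(\delta_y\cdot A,B)=(M,B')$. Apply Lemma \ref{trace} to $\D(\A^e)$ acting on
itself by tensor products. It gives
$$(M,B')=\sum_a(\delta_a\otimes M,B')=\sum_ac_a\,(E_{y,a},B),$$
with constants $c_a$ that do not depend on $B$. We combine this with Lemma
\ref{trace} for $\D_\Om$. It follows that the class in $V_w$ of a Weil object
of $\cA(\Om)$ is a linear combination of the $E_{y,a}$, where $y$ runs over
the fixed points in its support.

Every $y\in Y(w,m)$ lies in a stable set $\Om(I)$, namely the intersection of
all the $\Om(i)$ containing it. So the $E_{y,a}$ form a basis of $V_{w,y}$.
For different $y$ these spaces are orthogonal by Lemma \ref{basic}(d), so
their sum is direct.

For any Weil object $A$ of $\cA_r$, the complex \eqref{cech} consists of Weil
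objects. The summands whose index $I$ is moved by $\Fr_w$ do not contribute
to traces. So the class of $A$ is a linear combination of classes of Weil
objects of the categories $\cA(\Om(I))$ with $I$ stable. Hence the sum of the
$V_{w,y}$ is $V_w$.

Finally, $Y$ is smooth of relative dimension $2d$, so
$|Y(w,m)|=q^{2d(m-1)}|Y(w,1)|$. \qed

\section{The representations}

\subsection{Eigenvectors}
For a subgroup of $G_r\times T_r$, a superscript $j$ denotes its elements that
are trivial modulo $\vp^j$. A superscript $\Fr$ denotes the fixed points of
$(\Fr,\Fr_w)$. Put $\Gamma=G(\OO_r)$. An element $\xi\in\fg^*(\OO_m)$ defines
the character $\psi_\xi(1+a)=\psi(-\xi(a))$ of $\Gamma^{m'}$. In the same way
the characters of $T(w,r)^{m'}$ are the $\psi_\eta$, $\eta\in\ft^*(w,m)$.

\begin{lem}\label{eigen}
Let $y\in Y(w,m)$, and let $H\subset G_r\times T_r$ be a connected
Frobenius-stable subgroup fixing $y$. Let $\MM$ be a multiplicative rank one
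local system on $H$ whose trace function is a character $\tau$ of $H^{\Fr}$.
If a simple Weil object $E$ supported at $y$ is $(H,\MM)$-equivariant, then
$H^{\Fr}$ acts on its class by $\tau^{-1}$.
\end{lem}

\begin{proof}
The pullback of $E$ under the action map is isomorphic to $\MM\boxtimes E$.
Both complexes inherit Weil structures, because $\Theta$ is given by an
equivariant kernel. They are simple up to a shift, so the two structures
differ by a constant. Restriction to $1\in H$ shows that the constant is $1$.
Hence for $h\in H^{\Fr}$ the object $h^*E$ is $E$ with its Weil structure
multiplied by $\tau(h)$.
\end{proof}

The lemma applies to $G_r^{m'}\times T_r^{m'}$ and to every simple Weil object
supported at $y$. So $\Gamma^{m'}$ and $T(w,r)^{m'}$ act on $V_{w,y}$ by the
characters $\psi_{\xi(y)}$ and $\psi_{\mu(y)}$.

For a character $\theta$ of $T(w,r)$ let $V_{w,\theta}$ be the
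$\theta$-eigenspace in $V_w$. Define $\eta(\theta)$ by the condition that
$\theta$ extends $\psi_{\eta(\theta)}$.

\subsection{Whittaker vectors}
A \emph{Whittaker vector} is an eigenvector of $U^-(\OO_r)$ with the
character $\psi(-\chi)$.

\begin{thm}\label{whit}
For all $w$ and $\theta$ the space of Whittaker vectors in $V_{w,\theta}$ is
one-dimensional.
\end{thm}

\begin{proof}
Whittaker vectors lie in the sum of the $V_{w,y}$ with $y\in Y^\chi_m$. Fix
such a point and put $\eta=\mu(y)$. By Lemma \ref{slice} the group
$H=(U_r^-\times T_r)^m$ acts simply transitively on the fiber $\fB$ of
\ref{point}. Put $H'=(U_r^-\times T_r)^{m'}$. Then $\D_y$ consists of the
complexes on $\fB$ that are equivariant under $H'$ with respect to
$\LL(\chi+\eta)$.

Let $H''\subset H'$ be the product of the non-simple root subgroups. It is
connected, $\chi+\eta$ vanishes on it, and $H/H''$ is commutative. So the
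character $\psi(\chi+\eta)$ of $H'^{\Fr}$ has $q^e$ extensions to $H^{\Fr}$.
By the Lang isogeny each of them is the trace function of a multiplicative
local system $\MM$ on $H$ extending $\LL(\chi+\eta)$.

There is a unique simple $(H,\MM)$-equivariant perverse sheaf $E$ on $\fB$.
It lies in $\D_y$, and by uniqueness it admits a Weil structure. Its class is
non-zero, since $\Ext^*(E,E)=H^*(\fB,\Ql)=\Ql$. By Lemma \ref{eigen} we get
$q^e$ eigenvectors with distinct characters. Hence $V_{w,y}$ is induced to
$H^{\Fr}$ from the character $\psi(-\chi)\psi_\eta$ of $H'^{\Fr}$.

By Lemma \ref{slice} and Lang's theorem, the points $y$ with a given
$\eta\in\ft^*(w,m)$ form one orbit of $U^-(\OO_r)\times T(w,r)$, with
stabilizer $H^{\Fr}$. So the Whittaker vectors in the sum of these $V_{w,y}$
form the representation of $T(w,r)$ induced from $\psi_\eta$. Summing over
$\eta$, we get the regular representation of $T(w,r)$.
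\end{proof}

\subsection{The Coxeter torus of $\GL_n$}
Let $G=\GL_n$ and let $w$ be an $n$-cycle. Then $T(w,r)$ is the group of units
modulo $\vp^r$ of the unramified extension of degree $n$.

\begin{thm}\label{gln}
In this case $V_{w,\theta}$ is an irreducible representation of
$\GL_n(\OO_r)$ for every character $\theta$.
\end{thm}

\begin{proof}
Let $y\in Y(w,m)$, and let $C\subset W$ be the set of charts containing $y$.
Then $Cw=C$. Suppose that $C\ne W$, and choose $v\in C$ and $s\in S$ with
$sv\notin C$. If $u\alpha_s<0$, then $\Om_u\subset\Om_s$, so $uv\notin C$.
Thus every element of $C$ takes the root $\beta=v^{-1}\alpha_s$ to a positive
root. In particular $vw^i\beta>0$ for all $i$, which contradicts
$\sum_{i=1}^nw^i\beta=0$. So $y$ lies in all the charts.

Reduce modulo $\vp$, and choose a chart in which equal entries of $\mu$ are
adjacent. There $\xi(y)$ is conjugate to a triangular matrix with this
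diagonal. The point lies in every $\Om_s$. By \eqref{explicit} the entry
between two equal adjacent diagonal entries is non-zero. So $\xi(y)$ has a
cyclic vector.

It follows that every irreducible constituent of $V_{w,\theta}$ contains a
character $\psi_\xi$ with $\xi$ in companion form, so that
$\xi|_{\fu^-}=d\chi$. We claim that the constituent has a Whittaker vector
(cf.\ \cite{PS}). The group $U^-$ fixes a cyclic vector of $\xi$, so it meets
the centralizer of $\xi$ trivially, as a group scheme. The group
$U^-(\OO_r)^m$ acts on the $\psi_\xi$-eigenspace by commuting operators. The
characters of this group that agree with $\psi_\xi$ on $U^-(\OO_r)^{m'}$ are
permuted transitively by conjugation by $\Gamma^m$. Indeed, for even $r$
there is only one, and for odd $r$ every linear form on $\fu^-(\Fq)$ has the
form $\xi([a,\cdot\,])$. So $\psi(-\chi)$ occurs.

The average of such an eigenvector over $U^-(\OO_r)$ is a Whittaker vector.
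It is non-zero, since $\xi$ has trivial stabilizer in $U^-(\OO_m)$. Now
Theorem \ref{whit} shows that there is exactly one constituent.
\end{proof}

\subsection{Generic characters and supercuspidal representations}
Let $G$ be arbitrary again. We call $\theta$ \emph{generic} if the reduction
of $\eta=\eta(\theta)$ modulo $\vp$ lies in $\ft^\circ$ and has trivial
stabilizer in $W$. Then the stabilizer of $\eta$ in $G_m$ is $T_m$. Indeed,
modulo $\vp$ the stabilizer has Lie algebra $\ft$, so it normalizes $T$ and is
equal to $T$. The higher levels follow by induction.

By \eqref{regular} and Lang's theorem, the points of $Y(w,m)$ with $\mu=\eta$
form a $G(\OO_m)$-torsor. Choose such a point $y$, and lift it to a fixed
point $(g,\tilde\eta)$ of $\Fr_w$ in $(G\times\ft^\circ)(\breve\OO)$. Then
$T'=gTg^{-1}$ is a torus defined over $\OO$. We identify $T(w,r)$ with
$T'(\OO_r)$ by conjugation, and put $\xi=g\eta\in\fg^*(\OO_m)$.

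\begin{thm}\label{generic}
Let $\theta$ be generic.

(a) The representation $V_{w,\theta}$ of $\Gamma$ is irreducible, of
dimension
$$q^{N(r-2)}|G(\Fq)|/|T(w,1)|.$$

(b) The map $\theta\mapsto V_{w,\theta}$ is a bijection from the characters
with $\eta(\theta)=\eta$ to the irreducible representations of $\Gamma$ that
contain $\psi_\xi$. For even $r$,
$$V_{w,\theta}\simeq\Ind_{T'(\OO_r)\Gamma^m}^\Gamma(\theta\cdot\psi_\xi).$$

(c) Assume that $G$ is semisimple and that $w$ fixes no non-zero cocharacter.
Then the compact induction of $V_{w,\theta}$ from $G(\OO)$ to $G(\KK)$ is
irreducible and supercuspidal.
\end{thm}

\begin{proof}
(a) Every irreducible constituent of $V_{w,\theta}$ contains $\psi_\xi$. This
character has $|G(\OO_m)|/|T(w,m)|$ conjugates. If $r$ is odd, the commutator
pairing defined by $\psi_\xi$ on $\Gamma^m/\Gamma^{m'}=\fg(\Fq)$ has a radical
of index $q^{2N}$. So $\psi_\xi$ occurs with multiplicity at least $q^N$. In
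either case each constituent has dimension at least
$$D=q^{N(m'-m)}|G(\OO_m)|/|T(w,m)|,$$
which is the number in (a).

There are $|T(w,m')|$ characters $\theta$ with $\eta(\theta)=\eta$. By Theorem
\ref{main} the sum of the dimensions of their eigenspaces is
$q^{d(m'-m)}|G(\OO_m)|=|T(w,m')|\,D$. Each eigenspace is non-zero by Theorem
\ref{whit}. So each is irreducible of dimension $D$.

(b) Let $M_\theta$ be the $\psi_\xi$-eigenspace in $V_{w,\theta}$. By the
proof of (a) it has dimension $q^{N(m'-m)}$ and is irreducible under
$\Gamma^m$. Moreover, $V_{w,\theta}$ is induced from the representation
$M_\theta$ of $T'(\OO_r)\Gamma^m$.

The points of $Y(w,m)$ with the given $\xi$ and $\eta$ form the free orbit of
$y$ under $T(w,m)$. So $M_\theta$ is identified with the $\theta$-eigenspace
of $T(w,r)^m$ in $V_{w,y}$. Under this identification $gtg^{-1}$ acts as
$\theta(t)$ times the element $(gtg^{-1},t^{-1})$.

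Let $\Delta\subset G_r\times T_r$ be the subgroup of all pairs
$(gtg^{-1},t^{-1})$. It acts on the open set $gU^-To$ by conjugation on the
factor $U^-$. In \ref{point} we can take for $f$ a function of the
$T$-coordinate, which is $\Delta$-invariant. The group $\Delta^m$ acts
trivially on $\fB'$, and so does $\Delta$ if $r$ is even. By Lemma
\ref{eigen} the Frobenius-fixed points of these groups act trivially on
$V_{w,y}$. This gives the formula for even $r$.

For any $r$ it shows that $T'(\OO_r)^m$ acts on $M_\theta$ by $\theta$. We
also have $M_{\theta\theta'}\simeq M_\theta\otimes\theta'$ for every character
$\theta'$ of $T(w,m)$. Since $M_\theta$ is irreducible under $\Gamma^m$, the
$M_\theta$ are pairwise non-isomorphic. The sum of the squares of their
dimensions is $|T(w,m')|q^{2N(m'-m)}$, which is the index of $\Gamma^{m'}$ in
$T'(\OO_r)\Gamma^m$. So they are all the irreducible representations of this
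group lying over $\psi_\xi$, and Clifford theory gives (b).

(c) We follow the usual intertwining argument (cf.\ \cite{Ge}, \cite{A}). It
is enough to show that an element $\gamma\in G(\KK)$ intertwining
$V_{w,\theta}$ lies in $G(\OO)$. We may multiply $\gamma$ on both sides by
elements of $G(\OO)$. So we can assume that it intertwines the character of
$\Gamma^{r-1}$ defined by the reduction $\bar\xi\in\fg^*(\Fq)$. The Cartan
decomposition and duality of lattices then give lifts
$\xi_1,\xi_2\in\fg^*(\OO)$ of $\bar\xi$ with $\gamma\xi_1=\xi_2$.

The action map $G\times(\Lie T')^*\to\fg^*$ is smooth at $(1,\bar\xi)$. By
Hensel's lemma we can assume that $\xi_1$ and $\xi_2$ lie in $(\Lie T')^*$.
Their connected stabilizers are equal to $T'$, so $\gamma$ normalizes $T'$.
Hence it preserves the apartment of $T'$ over the maximal unramified
extension. By the assumption on $w$, the only Frobenius-fixed point of this
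apartment is the vertex whose stabilizer is $G(\OO)$. Therefore
$\gamma\in G(\OO)$.
\end{proof}

\subsection{Final remarks}
For even $r$, Z.~Chen and A.~Stasinski \cite{CS1} proved that the induced
representation in Theorem \ref{generic}(b) is the cohomological
representation $R_{T'}^\theta$ of Lusztig \cite{L1}. Hence
$V_{w,\theta}\simeq R_{T'}^\theta$ for generic $\theta$. This is the
counterpart in positive depth of the comparison in \cite{BP}. For odd $r$ the
representation $\pm R_{T'}^\theta$ is irreducible and contains $\psi_\xi$
by \cite{CS2}. So it is $V_{w,\theta'}$ for some $\theta'$ with the same
$\eta$. We have not checked that $\theta'=\theta$.

Lemma \ref{key} implies that $F_sA_v=0$ whenever $A_{sv}=0$. This is what
fails for $r=1$. There the constant sheaf, placed in a single chart, is an
object of the glued category, while $F_s$ takes it to a non-zero shift of
itself \cite[Lemma 6.1.1]{P}. These are the objects used in the counterexample
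of Bezrukavnikov and Polishchuk.

Unlike a category with a Frobenius action, the generic fiber of $Y$ can also
be twisted by a ramified homomorphism from the Galois group of $\KK$ to $W$.
Theorem \ref{geom} suggests that one should look for the forms of the
principal series attached to ramified tori in functions on these varieties.

\end{document}
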